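\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,slashed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\rr{{\mathbb R}}\def\BB{{\mathbb B}}\def\JJ{{\mathbb J}}
\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}\def\cO{{\mathcal O}}
\def\cQ{{\mathcal Q}}\def\cP{{\mathcal P}}\def\cL{{\mathcal L}}
\def\cR{{\mathcal R}}\def\cZ{{\mathcal Z}}\def\cU{{\mathcal U}}
\def\cJ{{\mathcal J}}\def\cC{{\mathcal C}}\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}\def\cB{{\mathcal B}}
\def\sH{{\mathsf H}}\def\sS{{\mathsf S}}\def\sh{{\mathsf h}}
\def\p{\partial}\def\i{{\rm i}}\def\rx{{\rm x}}\def\ry{{\rm y}}
\def\Op{{\rm Op}}\def\Diff{{\rm Diff}}\def\Ein{{\rm Ein}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\disc}{disc}

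\begin{document}
\title{Maximal Cauchy developments for the semiclassical Einstein--Dirac equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hadamard states, semiclassical Einstein equations, Dirac equation, Cauchy problem}
\begin{abstract}
We consider the Einstein equations in four dimensions whose source is the renormalized stress-energy tensor of a quantized Dirac field in a Hadamard state. For all values but one of a renormalization constant, we prove that every Cauchy datum on an arbitrary three-manifold has a unique maximal globally hyperbolic development. In particular back-reaction does not propagate faster than light. If the field is massive, the spacetime is determined by the initial three-metric and the initial quantum state alone. We also construct large families of Cauchy data, and show that uniqueness can fail for the excluded value of the constant.
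\end{abstract}
\maketitle

\section{Introduction}
\subsection{Back-reaction of quantum fields}
A main reason to impose the Hadamard condition on a state $\omega$ of a quantum field is that $\omega$ then has a smooth renormalized stress-energy tensor $T(g,\omega)$. The field can therefore act back on the metric $g$, through the \emph{semiclassical Einstein equations} \cite{W}
\begin{equation}\label{sce}
\cE(g,\omega):=\kappa_0g+\kappa_1\Ein+\kappa_2B^{(1)}+\kappa_3B^{(2)}-T(g,\omega)=0 .
\end{equation}
Here $\Ein$ is the Einstein tensor and $B^{(1)},B^{(2)}$ are the Euler--Lagrange tensors of $\int|{\rm Weyl}|^2$ and $\int R^2$. The real numbers $\kappa_0,\kappa_1$ encode the cosmological and Newton constants, and $\kappa_2,\kappa_3$ the remaining renormalization freedom.

On a given spacetime, Hadamard states for Dirac fields are well understood. G\'erard and Stoskopf \cite{GS} construct them from pseudodifferential projections on a Cauchy surface. In \eqref{sce} the spacetime is unknown. The class of Hadamard states depends on all derivatives of $g$, and the part of $T$ of highest order in $g$ is non-local. It is thus not clear that \eqref{sce} determines the future from the present, nor that it does so causally.

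\subsection{The Cauchy problem in semiclassical gravity}
The existence results we know of concern scalar fields and restricted classes of metrics. Cosmological spacetimes are treated in \cite{P,PS,GoS,MPS}, static ones in \cite{Sa,J} and conformally static ones in \cite{JM}. The linearization at Minkowski spacetime was computed for massless fields by Horowitz \cite{Ho}. It has been studied more recently by Galanda, Meda, Murro, Pinamonti and Schmid \cite{GMMPS}, following the analysis of a scalar model in \cite{MP}.

The general Cauchy problem was formulated by Ju\'arez-Aubry, Kay, Miramontes and Sudarsky \cite{JKMS}, with the Klein--Gordon field as a model. Their data are the three-metric, its first three time derivatives and a state, subject to an infinite sequence of constraints called the \emph{surface Hadamard condition}. They conjecture that such data have a unique Cauchy development, and they leave open the construction of data.

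\subsection{Content of this paper}
We solve these two problems for the Dirac field of mass $m\in\rr$. Let $3b$ be the coefficient of $-\Box R$ in the trace of \eqref{sce}. It vanishes for exactly one value of $\kappa_3$. Our main result, Theorem \ref{main}, is the analogue for \eqref{sce} of the theorem of Choquet-Bruhat and Geroch \cite{CG}:
\begin{quote}
\emph{If $b\neq0$, every Cauchy datum has a unique maximal globally hyperbolic development.}
\end{quote}
No symmetry, analyticity, smallness, compactness or bounded geometry is assumed. Although \eqref{sce} is non-local and non-linear in the state, it follows that the solution in the domain of dependence of an open set is fixed by the datum on that set. For $m\neq0$ the gravitational field has moreover no independent initial velocities: the three-metric and the quantum state determine the spacetime.

Two results complete the main theorem. On a compact Cauchy surface, \emph{every} Taylor series of a metric satisfying one open energy inequality is that of a solution (Theorem \ref{data}). The hypothesis $b\neq0$ cannot be dropped, since for $b=m=0$ uniqueness can fail (Theorem \ref{counter}). The analogue of the choice $b=0$ is the one made in \cite{P,PS} to lower the order of the cosmological equation.

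Let us describe the proof. We fix the state in the past and regard $\cE$ as a function of the metric. We show that this function satisfies tame estimates, by commuting the field equation with vector fields tangent to the light cones. Its linearization at an arbitrary metric and state has the form
\[
L=\nu\,\BB\log(-\Box/\mu_0)+b\,\JJ+\hbox{remainder},
\]
where $\BB,\JJ$ are fourth order operators acting on the spin $2$ and spin $0$ parts of the perturbation. Along null geodesics the remainder is as singular as the main term. We show that its dangerous parts either factor through the divergence of the perturbation, or are of the form $(\nabla\nabla-g\Box)\phi$. The former are harmless for conserved sources, and the latter are cancelled by a conformal change of the metric. We obtain a tame right inverse modulo gauge terms. Existence then follows by the Nash--Moser method, and uniqueness by duality.

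Several ingredients come from earlier work. The flat form of $L$ is that of \cite{Ho}. The logarithmic term is inverted in \cite{MPS} in cosmology, and superpositions of Klein--Gordon propagators are used in \cite{MP} on flat spacetime. We also borrow the splitting by spin from classical quadratic gravity \cite{N}, conormal energy estimates from \cite{MR} and scaling limits from \cite{HW}.

We do not decide the case $b=0$, $m\neq0$. We also say nothing about continuous dependence on the data, the size of the maximal development, or the selection of solutions without runaway behavior.

\subsection{Plan of the paper}
Section \ref{s2} recalls facts on Hadamard states and defines Cauchy data. In Section \ref{s3} we prove the tame estimates. Section \ref{s4} contains a calculus of retarded operators, which is used in Section \ref{s5} to solve the linearized equation. The main theorem is proved in Section \ref{s6}. In Section \ref{s7} we construct Cauchy data and the counterexample.

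\subsection{Notations}
The signature is $(-+++)$ and $\eta$ is the Minkowski metric. We write $x=(t,\rx)$, $y=(t',\ry)$, and primed indices refer to $y$. We set $P=-\nabla^a\nabla_a$, $(\dv v)_b=\nabla^av_{ab}$ and $(\nabla^s\xi)_{ab}=\nabla_{(a}\xi_{b)}$. A subscript $\eta$ marks operators on Minkowski spacetime.

\section{Hadamard states and Cauchy data}\label{s2}
\subsection{Background}
We use the conventions of \cite{GS}. Spacetimes are four dimensional, globally hyperbolic and equipped with a spin structure. The Dirac operator is $D=\slashed D+m$, and
\[
P_S:=D(m-\slashed D)=P+\tfrac14R+m^2 .
\]
We denote by $G=G_{\rm ret}-G_{\rm adv}$ the causal propagator of $D$. A \emph{state} means a gauge invariant quasi-free state. Its covariances $\Lambda^\pm$ are bisolutions with $\Lambda^++\Lambda^-=\i G$. It is \emph{Hadamard} if ${\rm WF}(\Lambda^\pm)'\subset\mathcal N^\pm\times\mathcal N^\pm$, where $\mathcal N^\pm$ are the two halves of the null cone. This property propagates from a neighborhood of any Cauchy surface, and the covariances of two Hadamard states differ by smooth kernels \cite{SV}.

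Near a spacelike Cauchy surface $\Sigma$ we use Gaussian coordinates, in which $g=-dt^2+h_t$, and local orthonormal frames $e_j(t)$ of $T\Sigma$ parallel along $\p_t$. As in \cite[Sect.~6]{GS}, the Dirac equation for half-densities becomes
\[
\p_t\psi=\i H(t)\psi,\qquad H(t)=H_0(t)+m\Gamma_0 .
\]
The coefficients of $H_0(t)$ are functions of the $e_j(t)$ and their spatial derivatives, and its principal symbol is $\Gamma(k)=\sum_j\Gamma_jk_j$, where $k_j=k\cdot e_j(t)$. The matrices $\Gamma_0=\i\gamma_0$, $\Gamma_j=-\gamma_0\gamma_j$ are anticommuting Hermitian involutions. The chirality $\gamma_5$ commutes with $H_0$ and anticommutes with $\Gamma_0$.

A state is determined by its \emph{Cauchy covariance}, an operator $0\leq c\leq1$ on $L^2(\Sigma)$. If $\cU(t,s)$ is the Cauchy evolution, then $\Lambda^+(t,s)=\i\,\cU(t,0)c\,\cU(0,s)\gamma_0$. We will use the following result of \cite[Sect.~6]{GS}. \emph{If $\Sigma$ is compact, there is a Hadamard state whose Cauchy covariance is a projection $p$, and $p(t)=\cU(t,0)p\,\cU(0,t)$ is a smooth family of classical pseudodifferential operators of order $0$, with principal symbol $\pi=\frac12(1+\Gamma(k)/|k|)$.}

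\subsection{The stress-energy tensor}
Let $\sigma(x,y)$ be the squared geodesic distance, positive at spacelike separation. The Hadamard parametrices of order $N$ for $P_S$ and $D$ are
\begin{equation}\label{had}
\sh=\frac1{4\pi^2}\Big(U\sigma^{-1}+\sum_{k\leq N}V_k\sigma^k\log\sigma\Big),\qquad \sH=(m-\slashed D_x)\sh .
\end{equation}
Here $U,V_k$ solve the transport equations, and $U$ is a scalar multiple of the parallel transport. For an expression $q$ of this type, let $q_\pm$ be its boundary value at $\sigma\mp\i0(t-t')$. For a Hadamard state, the kernels
\[
W^\pm:=\Lambda^\pm\mp\sH_\pm
\]
are of class $C^r$ near the diagonal, where $r\to\infty$ with $N$ \cite{SV}. Note that $W^++W^-=0$ where $\sigma>0$. The stress-energy tensor is
\begin{equation}\label{defT}
T_{ab}=\tfrac12\tr\big[\gamma_{(a}(\nabla_{b')}-\nabla_{b)})W^+\big]_{y=x}+C_{ab}.
\end{equation}
By \cite{DHP,Z} one can choose for $C_{ab}$ a universal polynomial of dimension $4$ in $m^2$, the curvature and its derivatives, so that $T$ is real and $\dv T=0$. We fix such a choice. Then $\dv\cE=0$ for all $(g,\omega)$, and the Dirac equation gives
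\begin{equation}\label{trace}
\tr_g\cE=3b\,PR-m\tr W^+(x,x)+F,
\end{equation}
where $F$ is a polynomial in the undifferentiated curvature. This defines the constant $b$. It is a non-constant affine function of $\kappa_3$, because $\tr_gB^{(2)}$ is a non-zero multiple of $PR$.

\subsection{Cauchy data}
\begin{definition}\label{defdata}
Let $\Sigma$ be a connected spin three-manifold. A \emph{Cauchy datum} on $\Sigma$ is a collection $(h^{(0)},\dots,h^{(3)},c)$ for which there is a metric $g=-dt^2+h_t$ near $\{0\}\times\Sigma$ such that:
\begin{enumerate}
\item $\p_t^jh_t|_{t=0}=h^{(j)}$ for $0\leq j\leq3$;
\item $c$ is the Cauchy covariance of a Hadamard state $\omega$ for $g$;
\item $\cE(g,\omega)$ vanishes to infinite order on $\Sigma$.
\end{enumerate}
A \emph{development} of the datum is a spacetime $(M,g)$ with Cauchy surface $\Sigma$ such that (1) holds in Gaussian coordinates, (2) holds, and $\cE(g,\omega)=0$ on $M$.
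\end{definition}
Conditions (1)--(3) are clearly necessary for a development to exist. They are the counterpart of the surface Hadamard condition of \cite{JKMS}.

\begin{lemma}\label{jets}
Conditions (2) and (3) only depend on $c$ and on the Taylor series of $h_t$ at $t=0$. If $m\neq0$, this series is determined by $(h^{(0)},c)$. If $m=0$ and $b\neq0$, it is determined by the Cauchy datum.
\end{lemma}
\begin{proof}
Let $g_1,g_2$ have the same Taylor series, and let $g_3$ be equal to $g_1$ for $t\leq0$ and to $g_2$ for $t\geq0$. If $c$ is Hadamard for $g_1$, then by propagation it is so for $g_3$, and then for $g_2$. The tensor $\cE$ of $g_3$ is smooth and agrees with that of $g_1$, resp.\ $g_2$, on one side of $\Sigma$. This proves the first claim.

The other claims are local. By the result of \cite{GS} recalled above, $c(t)=\cU(t,0)c\,\cU(0,t)$ has locally a classical full symbol, smooth in $t$, and $c^2=c$, $\p_tc=\i[H,c]$ as symbols. The part of $c(t)$ anticommuting with $\gamma_5$ has order $-1$. Let $\pi_1$ be its principal symbol. The first identity shows that $\pi_1$ anticommutes with $\Gamma(k)$, and the second that $[\Gamma(k),\pi_1]+m[\Gamma_0,\pi]=0$. Hence $\pi_1=m\Gamma_0/2|k|$.

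Suppose that $c$ is Hadamard for two metrics, with $h_{1,t}-h_{2,t}=t^ns+O(t^{n+1})$ and $n\geq1$. The frames differ by $-\frac12t^nse_j+O(t^{n+1})$. Thus $H_1-H_2=O(t^n)$, and $c_1(t)-c_2(t)=O(t^{n+1})$. If $m\neq0$, comparing the symbols $\pi_1$ gives $s=0$. If $m=0$, comparing the symbols $\pi$ shows that $sk$ is parallel to $k$ for all $k$, so $s$ is pure trace. For $n\geq4$, the coefficient of $t^{n-4}$ in the difference of the two expressions \eqref{trace} is a non-zero multiple of $b\tr s$. By (3) we have again $s=0$. We conclude by induction on $n$.
\end{proof}

\section{Dependence of Hadamard states on the metric}\label{s3}
\subsection{Model case}\label{model}
In Sections \ref{s3}--\ref{s5} we work on $\rr\times\mathbb T^3$. We fix a metric $g_0$, equal to $\eta$ outside a compact set, and so close to $\eta$ in $C^0$ that $t$ is a time function and the speed of light is less than $2$. We fix bisolutions $\Lambda_0^\pm$, obtained from the covariances of a Hadamard state by adding $\pm$ a smooth Hermitian bisolution. Positivity plays no role in these sections.

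The germ at a point of any spacetime with a Hadamard state can be realized in this way, in any coordinates such that $g=\eta$ at that point. It suffices to cut off $g-\eta$, to choose a Hadamard state for the resulting metric, and to cut off the Cauchy data of the smooth difference of the two states.

Let $\delta>0$ be small and let $u$ be a small smooth symmetric tensor supported in $\{|t|<2\delta\}$. We set $g=g_0+u$, and trivialize spinors by the Gram--Schmidt frame $(e_a)$ of $g$. Let $\Lambda^\pm$ be the bisolutions for $g$ which equal $\Lambda_0^\pm$ for $t,t'<-2\delta$, and let $\cE(u)$ be the corresponding tensor \eqref{sce}. On an open past set, $\cE(u)$ only depends on the restriction of $u$ to that set.

Near the diagonal we use the coordinates $(x,z)$ defined by
\[
y=y(x,z)=\exp_x(-z^ae_a),\qquad\hbox{so that }\sigma=z\cdot\eta z,\quad z_a=\tfrac12\nabla_a\sigma .
\]
We take $\delta$ so small that they are valid for $|x-y|\leq100\delta$, and that the corresponding geodesics stay within $\delta/2$ of the straight segments.

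\subsection{Tame estimates}
We allow $u$ to depend smoothly on a parameter $\epsilon\in[-1,1]^2$, which we count among the variables $x$. We assume that $\|u\|_{C^{k_0}}\leq\varepsilon_0$ and set
\[
\langle u\rangle_k=1+\|u\|_{C^{k+k_0}} .
\]
The integer $k_0$ will be increased, and $\varepsilon_0$ decreased, finitely many times. Constants never depend on $u$. By interpolation, $\langle u\rangle_j\langle u\rangle_k\leq C_{jk}\langle u\rangle_{j+k}$.

A smooth function $a$ depending on $u$ is \emph{tame} if $\|a\|_{C^k}\leq C_k\langle u\rangle_k$ for all $k$. Tameness is preserved by products, derivatives, compositions, inverses and by solving ordinary differential equations. Hence $y(x,z)$, its inverse in $z$, the parallel transport and the Hadamard coefficients are tame. We denote by $\Diff^n$ the differential operators of order at most $n$ with tame coefficients. An \emph{amplitude of regularity $r$} is a function $a(x,z)$, defined for $|t|,|t'|\leq2\delta$ and $|\rx-\ry|\leq20\delta$, such that
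\[
|\p_x^\alpha\p_z^\beta a|\leq C_\alpha\langle u\rangle_{|\alpha|}\quad\hbox{for all $\alpha$ and }|\beta|\leq r .
\]

\begin{proposition}\label{tame}
Given $r$, if $N$ and $k_0$ are large enough, then $W^\pm(x,y)$ and $W^\pm(y,x)$ are amplitudes of regularity $r$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $\cZ$ be the set of vector fields $\p_x$ (at fixed $z$) and $\Omega_{ab}=z_a\p_{z^b}-z_b\p_{z^a}$. They annihilate $\sigma$. Conversely, if $X^az_a=0$, the homotopy formula
\[
X_a(z)=z^b\int_0^1s\,(\p_bX_a-\p_aX_b)(sz)\,ds
\]
expresses $X^a\p_{z^a}$ in terms of the $\Omega_{ab}$. So every tame vector field annihilating $\sigma$ is a tame combination of elements of $\cZ$. In particular $\cZ$ generates the same module as the set $\cZ'$ obtained by exchanging $x$ and $y$.

Let $P_S'$ be the transpose of $P_S$, acting in $y$. By the Gauss lemma, $(g^{ab}-\eta^{ab})z_b=0$ in the coordinates $z$. Therefore
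\[
P_S'=P_\eta+\sum A_{ab}\Omega_{ab}+A,
\]
where $A_{ab},A$ are tame first order operators in $z$. The elements of $\cZ$ commute with $P_\eta$ and span a Lie algebra. So for a product $Z^I$ of $k$ of them,
\begin{equation}\label{comm}
[P_S',Z^I]=\sum_{|J|\leq k}A_{IJ}Z^J ,
\end{equation}
where $A_{IJ}$ is of first order in $z$. Its coefficients are $O(\langle u\rangle_{k-|J|})$ in any fixed $C^{r'}$ norm, if $k_0$ is large. The same holds for $P_S$ acting in $x$ and for $\cZ'$.

\emph{Step 2.} Let $W=W^\pm$. By the transport equations and the symmetry of the Hadamard coefficients \cite{Mo,K}, both $P_SW$ and $P_S'W$ are of the form
\begin{equation}\label{source}
a\,(\sigma^{N-1}\log\sigma)_\pm+a',\qquad a,a'\hbox{ tame}.
\end{equation}
The singular factor is of class $C^{N-2}$ and is annihilated by $\cZ$. Hence $Z^I$ applied to \eqref{source} is $O(\langle u\rangle_k)$ in $C^{N-2}$. For $N'>N$, the difference of the kernels $W$ of orders $N$ and $N'$ is also of the form \eqref{source}. Taking $N'$ large, we see that all $Z^IW$ are of class $C^{N-2}$. This holds jointly in $\epsilon$, since the kernel of order $N'$ solves wave equations with $C^{N'-2}$ sources and with data independent of $\epsilon$.

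\emph{Step 3.} For $t,t'\leq-3\delta$, neither $W$ nor $\cZ'$ depends on $u$. Fix $y$ with $t'\in[-5\delta,-3\delta]$. We apply the $H^{r'}$ energy estimate for $P_S$ to the functions $Z'^IW(\cdot,y)$, $|I|\leq k$, in a truncated cone with base $\{t=-4\delta,\ |\rx-\ry|\leq60\delta\}$. By \eqref{comm}, the terms with $|J|=k$ are handled by Gronwall's lemma. By induction on $k$ the others are $O(\langle u\rangle_{k-|J|}\langle u\rangle_{|J|})=O(\langle u\rangle_k)$.

By Sobolev's inequality and Step 1, this bounds the Cauchy data of $Z^IW(x,\cdot)$ on $\{t'=-4\delta,\ |\rx-\ry|\leq40\delta\}$ by $C\langle u\rangle_k$ in $C^{r'-3}$, for $|t|\leq2\delta$. We now fix $x$ and repeat the argument with $P'_S$ and $\cZ$. For $r'$ and $N$ large, we obtain $\|Z^IW\|_{C^r}\leq C\langle u\rangle_k$. By Step 1 the same holds with $\cZ'$.
\end{proof}

Only finitely many $z$-derivatives of amplitudes will be needed. We fix $r$, then $N$, large enough and stop mentioning the regularity.

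By \eqref{defT}, $\cE(u)$ is tame. Using the parameter $\epsilon$, we see that $Lv:=\p_\epsilon\cE(u+\epsilon v)|_{\epsilon=0}$ is linear in $v$, that $Lv$ is tame for each fixed $v$, and that
\begin{equation}\label{quad}
\|\p_\epsilon^j\cE(u+\epsilon v)|_{\epsilon=0}\|_{C^k}\leq C_k\|v\|^j_{C^{k+k_0}}\quad\hbox{for }j=1,2,\ \|u\|_{C^{k+k_0}}\leq\varepsilon_0 .
\end{equation}
Differentiating the identity $\dv\cE=0$, we also get
\begin{equation}\label{bianchi}
\dv L\in\Diff^1 .
\end{equation}

\section{A calculus of retarded operators}\label{s4}
\subsection{Functions of the wave operator}
Let $\cF$ be the space of smooth tensors on $\{t\leq\delta\}$ which vanish for $t\leq0$. For $\tau\geq1$ we set
\[
\|f\|_k=\sum_{|\alpha|\leq k}\|e^{-\tau t}\p^\alpha f\|_{L^2},\qquad [f]_{n,k}=\sum_{j\leq k}\langle u\rangle_j\|f\|_{n+k-j}.
\]
Estimates in these norms are meant for all $k$ and all $\tau\geq\tau_k$, with $C_k,\tau_k$ independent of $u$ and $\tau$. We write $A\in\cO^n$ if $\|Af\|_k\leq C_k[f]_{n,k}$. For fixed $l$ this implies $[Af]_{l,k}\leq C_k[f]_{l+n,k}$, after increasing $k_0$. Thus $\Diff^n\subset\cO^n$ and $\cO^n\cO^{n'}\subset\cO^{n+n'}$.

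Let $\mu_0>0$, to be fixed in Proposition \ref{scaling}, and let $\Xi=\{{\rm Re}\,\zeta\leq\mu_0+1,\ |{\rm Im}\,\zeta|\leq1\}$. For $\zeta\in\Xi$ let $w=(P-\zeta)^{-1}f$ be the retarded solution. The term $\zeta$ commutes with derivatives, and up to a bounded error it contributes positively to the energy. The usual energy estimate therefore holds uniformly:
\begin{equation}\label{energy}
\|w\|_{k+1}+\langle\zeta\rangle^{1/2}\|w\|_k\leq C_k\tau^{-1}[f]_{0,k},\qquad\zeta\in\Xi .
\end{equation}
It remains true if an element of $\Diff^1$ is added to $P$. Since $\zeta w=(P-\zeta)^{-1}Pf-f$, we have $w=O(\langle\zeta\rangle^{-1})$ in $\cF$. So we can set
\[
\phi(P)=\frac1{2\pi\i}\int_{\p\Xi}\phi(\zeta)(P-\zeta)^{-1}d\zeta
\]
if $\phi$ is holomorphic outside $]-\infty,\mu_0]$ and decays like a negative power of $|\zeta|$. By the resolvent identity $\phi\mapsto\phi(P)$ is multiplicative, and it sends $\zeta^{-1}$ to $P^{-1}$. It extends to functions of polynomial growth by $\phi(P)=P^j(\zeta^{-j}\phi)(P)$.

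We set $\ell=\log(P/\mu_0)$. Collapsing the contour onto the real axis gives
\begin{equation}\label{stieltjes}
(P\ell)^{-1}=(P-\mu_0)^{-1}-\int_0^\infty(P+\mu)^{-1}\frac{d\mu}{\mu\,(\log^2(\mu/\mu_0)+\pi^2)} .
\end{equation}
The measure in \eqref{stieltjes} is finite, so $(P\ell)^{-1}$ satisfies the same estimates as $P^{-1}$.

\subsection{Kernels}
Let $E_\phi(z)$ be the convolution kernel of $\phi(P_\eta)$. It is Lorentz invariant and supported in the forward cone, and $z_aE_\phi=2\p_aE_{\phi'}$. If $E$ is a distribution supported in the forward cone and $a$ is an amplitude, we set
\[
\Op(aE)f(x)=\langle E(z),\,a(x,z)f(y(x,z))\rangle ,
\]
where $f(y)$ is parallel transported to $x$. Integrating by parts, we see that $\Op(a\,\p_z^\beta E)$ is a sum of operators $\Op(a'E)\Diff^{|\beta|}$.

Let $F_{k,\zeta}$ be $E_\phi$ for $\phi=k!\,(\cdot-\zeta)^{-k-1}$. Hadamard's construction, see \cite[Sect.~17.4]{H} and \cite{DW}, gives tame $U_k,r_N$, independent of $\zeta$, such that
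\[
\sum_{k\leq N}\Op(U_kF_{k,\zeta})(P-\zeta)=1+\Op(r_NF_{N,\zeta}).
\]
The coefficient $U_0=1+O(|z|^2)$ is scalar. It follows that
\begin{equation}\label{param}
\phi(P)=\sum_{k\leq N}(-1)^k\Op(U_kE_{\phi^{(k)}})-\frac1{2\pi\i}\int_{\p\Xi}\phi(\zeta)\Op(r_NF_{N,\zeta})(P-\zeta)^{-1}d\zeta .
\end{equation}
If the time frequency has a large fixed negative imaginary part, then $|\xi\cdot\eta\xi-\zeta|\geq\langle\xi\rangle+\langle\zeta\rangle^{1/2}$ for $\zeta\in\Xi$. So $F_{N,\zeta}=O(\langle\zeta\rangle^{-2})$ in $C^4_{\rm loc}$ for $N$ large. By analytic continuation from $\zeta^{-s}\phi$, formula \eqref{param} therefore holds for $\phi(P)=\ell$. In this case we denote the finite sum in \eqref{param} by $\ell_N$.

For an expression $q$ in $\sigma$ and $\log\sigma$, we set $\disc q=1_{\{z^0>0\}}(q_+-q_-)$, a distribution on $\{z\neq0\}$. Riesz's formula for $E_{\zeta^{-s}}$ reads
\[
\disc\sigma^{s-2}=C\,4^s\,\frac{\Gamma(s)}{\Gamma(2-s)}\,E_{\zeta^{-s}},\qquad C\neq0 .
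\]
Hence on $\{z\neq0\}$ the kernels $E_{\log}$, $E_{1/\zeta}$, $E_{\zeta^{-k-2}}$ are non-zero multiples of $\disc\sigma^{-2}$, $\disc\sigma^{-1}$, $\disc(\sigma^k\log\sigma)$. Likewise $\disc(\sigma^{-1}\log\sigma)$ is a combination of $E_{\zeta^{-1}\log\zeta}$ and $E_{1/\zeta}$.

\begin{lemma}\label{bounded}
\begin{enumerate}
\item $\Op(aE)\in\cO^0$ if $E$ is a measure, or $E=z_aE_{\log}$, or $E=E_{\zeta^{-1}\log\zeta}$.
\item $\Diff^4(\ell-\ell_N)\subset\cO^0$ and $\ell\in\cO^1$.
\item $\Op(a\,\p^\beta E_{\log})\in\Diff^{|\beta|}\ell+\cO^{|\beta|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Differentiating under the pairing gives
\begin{equation}\label{leibniz}
\p^\alpha\Op(aE)=\sum_{|\beta|\leq|\alpha|}\Op(a_{\alpha\beta}E)\p^\beta,\qquad\|a_{\alpha\beta}\|_{C^{10}}\leq C\langle u\rangle_{|\alpha|-|\beta|}.
\end{equation}
A retarded operator bounded on $L^2$ is bounded on each $L^2(\{t<s\})$, hence for the weight $e^{-\tau t}$, with the same norm. So it suffices to bound $\Op(aE)$ on $L^2$ by $C\|a\|_{C^{10}}$, in the scalar case. For a measure this follows from Minkowski's inequality, since $x\mapsto y(x,z)$ is a diffeomorphism close to the identity.

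For the two other cases, note that multiplying a kernel by a $C^9$ function of $(x,y)$ preserves $L^2$ boundedness, as one sees by expanding the function in a Fourier series. For $\phi=\zeta^{-1}\log\zeta$, the operator $\phi(P)$ is bounded on $L^2$ by \eqref{energy}, and $E_{\phi^{(k)}}$ is locally integrable for $k\geq1$. By \eqref{param}, $\Op(U_0E_\phi)$ is bounded, and hence so is $\Op(aE_\phi)$.

For $\phi=\zeta^{-1}$, the operators $P^{-1}\p_\mu$ are bounded on $L^2$, by duality with the advanced energy estimate. The integral in \eqref{param} equals $\Op(r_NF_{N,0})P^{-1}$, and $E_\phi$ and $\p E_{\phi^{(k)}}$, $k\geq1$, are measures. So the operators $\Op(U_0E_{1/\zeta})\p_\mu$ are bounded, and hence so is $\Op(a\,\p_aE_{1/\zeta})=\frac12\Op(a\,z_aE_{\log})$.

(2) The first claim follows from (1) and the bound on $F_{N,\zeta}$. On $\{z^0>0\}$ the kernel $E_{\log}$ is a multiple of
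\[
-2\delta'(\sigma)=\p_0\Big(\frac{\delta(\sigma)}{z^0}\Big)+\p_a\Big(\frac{z^a\log z^0}{(z^0)^2}\,\delta(\sigma)\Big).
\]
The two brackets are finite measures near $0$. By homogeneity, the resulting extension differs from $E_{\log}$ by a multiple of the Dirac mass at $0$. So $\ell\in\cO^1$ by (1).

(3) By (1) and (2), $\Op(aE_{\log})-a(x,0)\ell\in\cO^0$. In \eqref{leibniz} we have $a_{\alpha\beta}(x,0)=\delta_{\alpha\beta}a(x,0)$ for $|\beta|=|\alpha|$. So derivatives can be moved from the right to the left, and the claim follows by induction on $|\beta|$.
\end{proof}

\subsection{Extension to the diagonal}
Fix $u$ and a point $x_0$. In normal coordinates $w$ at $x_0$, let $(\rho_\lambda f)(w)=f(\lambda w)$, componentwise, and let $A_\lambda=\rho_\lambda^{-1}A\rho_\lambda$. We say that $A$ has \emph{scaling order} $\leq n$ if for all $x_0$ and all $\varepsilon>0$ the kernel of $A_\lambda$ is $O(\lambda^{n+\varepsilon})$ in $\mathcal D'(\rr^8)$ as $\lambda\to\infty$.

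For a differential operator this is the usual order. Composition with a differential operator of order $j$ raises the scaling order by at most $j$. If $E$ is homogeneous of degree $-d$ up to logarithms, then $\Op(aE)$ has scaling order $\leq d-4$. In a radially parallel frame we have $\lambda y(w/\lambda,z/\lambda)=w-z+O(\lambda^{-2})$, and hence
\begin{equation}\label{scalog}
(\ell_N)_\lambda=\log(\lambda^2P_\eta/\mu_0)+O(\lambda^{-2}\log\lambda).
\end{equation}

We introduce two classes of finite sums, in which $a$ denotes an amplitude:
\[
\begin{array}{rl}
\cQ^{p,d}:&\sum a\,z^\alpha\sigma^{-p},\quad 2p-|\alpha|\leq d,\\[1mm]
\cL:&\sum a\,\p_z^\beta e,\quad|\beta|\leq2,\quad e\in\{\sigma^{-1}\log\sigma,\ \log\sigma,\ \log^2\sigma\}.
\end{array}
\]
The index $p$ measures the singularity on the light cone, and $d$ the singularity on the diagonal. The classes $\cQ^{p,d}$ increase with $p$ and $d$. Since $\nabla_a\sigma=2z_a$ and $z^az_a=\sigma$, we have
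\begin{equation}\label{rules}
\nabla_a\cQ^{p,d}\subset z_a\cQ^{p+1,d+2}+\cQ^{p,d+1},\qquad P\cQ^{p,d}\subset\cQ^{p+1,d+2}.
\end{equation}
The same holds at $y$ with $z_{c'}:=\frac12\nabla_{c'}\sigma$, which is the parallel transport of $-z$. An \emph{extension} of $q$ is a finite sum of operators $\Op(aE)$ whose kernel off the diagonal is $\disc q$.

\begin{lemma}\label{ext}
\begin{enumerate}
\item Let $n\geq0$ and $d\leq n+4$. Each $q\in\cQ^{n+2,d}$ has an extension of scaling order $\leq d-4$ which belongs to $\Diff^n\ell+\cO^n$, and to $\cO^n$ if $d\leq n+3$.
\item Each $q\in\cL$ has an extension in $\cO^2$ of scaling order $\leq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p\geq3$, $\sigma^{-p}$ is a multiple of $P_\eta^{p-2}\sigma^{-2}$, and $z_a\sigma^{-p}$ is a multiple of $\p_a\sigma^{1-p}$. By induction on $p$, the monomial $z^\alpha\sigma^{-p}$ is therefore a combination of terms $\p^\beta(z^{\alpha'}\sigma^{-2})$ of the same degree, where either $\alpha'=0$ or $|\beta|\leq p-2$. We extend them by replacing $\sigma^{-2}$ with a multiple of $E_{\log}$.

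By Lemma \ref{bounded}, the terms with $\alpha'\neq0$ give elements of $\cO^n$. Those with $\alpha'=0$ have $|\beta|\leq d-4$, and give elements of $\Diff^{|\beta|}\ell+\cO^{|\beta|}\subset\cO^{|\beta|+1}$. This proves (1). Statement (2) follows from Lemma \ref{bounded} (1).
\end{proof}

\section{The linearized equation}\label{s5}
We will use the following operators, where $\phi$ is a function and $\xi$ a one-form:
\[
\begin{array}{c}
\cR\phi=\nabla\nabla\phi+gP\phi,\qquad \cR^*v=\dv\dv v+P\tr v,\qquad K\xi=2\nabla^s\xi-g\dv\xi,\\[2mm]
\JJ=\cR\cR^*,\qquad\BB=P^2+2\nabla^s\dv P+\nabla\nabla\dv\dv-\frac13\JJ .
\end{array}
\]
We have $\dv K=-P+{\rm Ric}$. On Minkowski spacetime $\cR^*$ is the linearized scalar curvature, and $\BB_\eta,\JJ_\eta$ are $P_\eta^2$, resp.\ $3P_\eta^2$, times the projections on transverse tensors of spin $2$, resp.\ $0$.

\subsection{The kernel off the diagonal}
The kernel of $L$ has indices $ab$ at $x$ and $c'd'$ at $y$. We symmetrize in each pair without mention, and set
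\[
\cP^d=z_az_bz_{c'}z_{d'}\cQ^{6,d+4}+z_az_b\cQ^{5,d+2}+z_{c'}\cQ^{5,d+1}+\cQ^{4,d},
\]
where the remaining indices are carried by the amplitudes.

\begin{proposition}\label{kernel}
Off the diagonal the following holds.
\begin{enumerate}
\item The kernels of $L$ and $\BB\ell_N$ belong to $\disc(\cP^8+\cL+\nabla_{c'}\cL)$. The kernel of $L$ is not zero.
\item There are constants $\nu',\nu''$ such that the kernel of
\[
\varphi\mapsto L(\varphi g)-(\nu'\cR+\nu''gP)\ell_N\varphi
\]
belongs to $\disc(\cQ^{4,5}+\cL)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1.} Let $x\notin{\rm supp}\,v$. We identify the spinors of the metrics $g+\epsilon v$ as in \cite{BGM}, and let $D$ act on half-densities. The variation formula of \cite{BGM} then reads
\[
\dot D=-\tfrac14(v^{cd}\gamma_c\nabla_d+\nabla_d\,v^{cd}\gamma_c).
\]
Near $(x,x)$ we have $\dot W^+=\dot\Lambda^+=-G_{\rm ret}\dot D\Lambda^+-\Lambda^+\dot DG_{\rm adv}$. This vanishes if ${\rm supp}\,v$ does not meet $J^-(x)$, so we can assume that $t'<t$ on ${\rm supp}\,v$. We may then replace $G_{\rm ret}$ by $G$ and $G_{\rm adv}$ by $-G$, which gives
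\begin{equation}\label{kubo}
\dot W^+=\i(\Lambda^-\dot D\Lambda^+-\Lambda^+\dot D\Lambda^-).
\end{equation}
For $t'<t$, the kernels $\Lambda^\pm(x,y)$ and $\Lambda^\mp(y,x)$ are boundary values from the same side, so they can be multiplied. Set $\sS=(\sH+W^+)(x,y)$ and $\sS'=(\sH+W^+)(y,x)$. By \eqref{defT} and \eqref{kubo}, the kernel of $L$ is a non-zero multiple of $\disc\Pi$, where
\[
\Pi=\tr\gamma_a\big(\nabla_b\nabla_{d'}\sS\,\gamma_{c'}\sS'-\nabla_b\sS\,\gamma_{c'}\nabla_{d'}\sS'-\nabla_{d'}\sS\,\gamma_{c'}\nabla_b\sS'+\sS\,\gamma_{c'}\nabla_b\nabla_{d'}\sS'\big),
\]
plus terms containing $W^++W^-$ or its derivatives. The amplitude $W^++W^-$ vanishes for $\sigma>0$, hence to high order on the cone. These last terms are therefore amplitudes times the indicator function of the forward cone, and they belong to $\disc\cL$.

\emph{Step 2.} The kernels $\sS,\sS'$ are sums of terms $a\,\p_z^\beta e$ with $|\beta|\leq1$ and $e\in\{\sigma^{-1},\log\sigma,1\}$. The terms of $\Pi$ containing a logarithm are thus of the form $a\log\sigma\,\p^\beta e$ or $a\log\sigma\,\nabla_{d'}(a'\p^\beta e)$, with $|\beta|\leq2$. By the Leibniz rule $\log\sigma\,\p^\beta e\in\cL+\cQ^{3,4}$. Hence these terms belong to $\cL+\nabla_{c'}\cL+\cQ^{4,5}$.

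\emph{Step 3.} Let $Y$ be the parallel transport of spinors and $\slashed z=\gamma(z)$. Modulo $\cQ^{1,2}$ and logarithmic terms, we have $\sS=A\sigma^{-2}$ and $\sS'=A'\sigma^{-2}$, where $A=f\slashed zY$, $A'=-fY^{-1}\slashed z$, and $f$ is scalar and does not vanish. Modulo $z_{d'}\cQ^{5,9}+\cQ^{4,8}$, the rational part of $\Pi$ consists of
\[
16\,z_bz_{d'}\sigma^{-6}\tr(\gamma_aA\gamma_{c'}A')
\]
and of multiples of
\[
(\nabla_bz_{d'})\sigma^{-5}\tr(\gamma_aA\gamma_{c'}A'),\quad z_b\sigma^{-5}\tr(\gamma_a\nabla_{d'}A\,\gamma_{c'}A'),\quad z_b\sigma^{-5}\tr(\gamma_aA\gamma_{c'}\nabla_{d'}A').
\]
Since $\slashed z\gamma_a\slashed z=2z_a\slashed z-\sigma\gamma_a$, we have $\tr(\gamma_aA\gamma_{c'}A')=8f^2z_az_{c'}$ modulo $\sigma$. So the first two terms are in $\cP^8$, and the pole of order $6$ is really present.

Consider the last two terms. If $\nabla_{d'}$ falls on $f$ or $Y$, the same identity produces a factor $z_a$ or $\sigma$. If it falls on $\slashed z$, we get the trace of four Clifford multiplications, in which $z$ is contracted with the index $a$, with the index $c'$, or with $\nabla_{d'}z$. As $z\cdot\nabla_{d'}z=z_{d'}$, these terms are also in $\cP^8$.

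\emph{Step 4.} The kernel of $\ell_N$ is $\disc(a\sigma^{-2}+q+a'\log\sigma)$, where $q\in\cQ^{1,2}$ and $a$ is a scalar multiple of the parallel transport. Apart from multiples of $\log\sigma$, we obtain from \eqref{rules} that the kernels of $P\ell_N$, $\dv P\ell_N$ and $\dv\dv\ell_N$ come respectively from
\[
\cQ^{3,6},\qquad z_{c'}\cQ^{4,8}+\cQ^{3,7},\qquad z_{c'}z_{d'}\cQ^{4,8}+\cQ^{3,6}.
\]
Applying \eqref{rules} again to each term of $\BB$ completes the proof of (1).

\emph{Step 5.} For $v=\varphi g$ we have $\dot D=-\frac14(\varphi D+D\varphi)+\frac12m\varphi$, and only the last term contributes to \eqref{kubo}. So $\Pi$ is replaced by a multiple of $m\tr\gamma_a(\nabla_b\sS\,\sS'-\sS\nabla_b\sS')$. The term in which both factors come from $\slashed D\sh$ anticommutes with $\gamma_5$, so it has zero trace. What remains is in $\cQ^{4,6}+\cL$. Its part of degree $-6$ is the same as on Minkowski spacetime, hence is a constant combination of $z_az_b\sigma^{-4}$ and $g_{ab}\sigma^{-3}$. The leading parts of the kernels of $\cR\ell_N$ and $gP\ell_N$ span these combinations, which proves (2).
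\end{proof}

\subsection{The scaling limit}
\begin{proposition}\label{scaling}
There are real constants $\nu\neq0$ and $\mu_0>0$, independent of the metric and of the state, such that at every point
\begin{equation}\label{limit}
\lambda^{-4}L_\lambda=\nu\,\BB_\eta\log(\lambda^2P_\eta/\mu_0)+b\,\JJ_\eta+O(\lambda^{-2}\log\lambda)\quad\hbox{in }\mathcal D'(\rr^8).
\end{equation}
\end{proposition}
\begin{proof}
Fix $v\in C_0^\infty(\rr^4)$ and set $s=\lambda^{-1}$. After dilation, the metric $g+\epsilon\rho_\lambda v$ becomes $g(sw)+\epsilon v(w)$ and the mass becomes $sm$. The parametrix \eqref{had} is covariant under dilations, except that $\log\sigma$ is shifted by $2\log s$. So $s^4T(sw)$ is the stress-energy tensor of the dilated problem, plus $\log s$ times a local curvature tensor of dimension $4$.

Let $W_s$ be the kernel $W^+$ of the dilated problem. In the past of ${\rm supp}\,v$ it is independent of $\epsilon$, and it is $O(s^3\log s)$ in $C^r$. As in the proof of Proposition \ref{tame}, it is obtained from these data by solving two wave equations with sources \eqref{source}. Up to an error $O(s^3\log s)$, also after differentiation in $\epsilon$, we may therefore replace the data by $0$.

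The solution with zero data is many times differentiable in $w,w',\epsilon,s$ and the mass. Its derivative in $s$ at fixed mass vanishes at $s=0$, because $g(sw)=\eta+O(s^2)$. Its part which is odd in the mass comes from the term $m\sh$ of $\sH$. This part commutes with $\gamma_5$, so it does not contribute to \eqref{defT}. We obtain, locally uniformly,
\[
\lambda^{-4}L_\lambda v=L_\eta v+\log\lambda\,\Theta v+O(\lambda^{-2}\log\lambda).
\]
Here $\Theta$ is a homogeneous fourth order operator with constant coefficients. The operator $L_\eta$ is the linearization for $m=\kappa_0=\kappa_1=0$ at the Minkowski vacuum, for which $W^+=0$ and $\cE=0$.

For $L=L_\eta$ there is no error term, so $L_\eta-\frac12\Theta\log P_\eta$ is homogeneous of order $4$. This operator and $\Theta$ are retarded Lorentz invariant convolutions. By covariance and conservation, they annihilate the range of $\nabla^s$ and their ranges are divergence free. At an imaginary timelike momentum, their Fourier--Laplace transforms are thus ${\rm SO}(3)$ invariant maps on symmetric tensors over $\rr^3$. By Schur's lemma, homogeneity and analytic continuation, both operators are combinations of $\BB_\eta$ and $\JJ_\eta$.

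By \eqref{trace} we have $\tr L_\eta=3bP_\eta\cR_\eta^*=b\tr\JJ_\eta$, while $\tr\BB_\eta=0$. Hence $L_\eta=\BB_\eta(\nu\log P_\eta+\nu_1)+b\JJ_\eta$ with real $\nu,\nu_1$. By Proposition \ref{kernel}, $L_\eta$ is not local, so $\nu\neq0$. We take $\mu_0=e^{-\nu_1/\nu}$.
\end{proof}

\subsection{Structure of the linearized operator}
\begin{proposition}\label{structure}
There are $A_1,A_1'\in\cO^1$, $A_2,A_2',A_2''\in\cO^2$ and $Q\in\Diff^2$ such that
\begin{align}
L&=\nu\BB\ell+b\JJ+\cR(A_1+A_1'\dv)+A_2+A_2'\dv+Q\ell,\label{str1}\\
L(\varphi g)&=\cR(3bP+\nu'\ell)\varphi+\nu''g\,\ell P\varphi+A_2''\varphi.\label{str2}
\end{align}
\end{proposition}
\begin{proof}
By \eqref{scalog} and \eqref{limit}, the operator $L'=L-\nu\BB\ell_N-b\JJ$ has scaling order $\leq2$. Off the diagonal, its kernel is $\disc q$ modulo $\disc(\cL+\nabla_{c'}\cL)$, with $q\in\cP^8$. Expanding the amplitudes at $z=0$, we write $q=q_8+q_7+q_6$, where $q_6\in\cP^6$ and $q_8,q_7$ are homogeneous in $z$ of degrees $-8,-7$. The bound on the scaling order forces $\disc q_8=0$, and then $\disc q_7=0$.

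If $p\geq3$, differentiating $\sigma q'$ and $\sigma^2q'$ for $q'\in\cQ^{p,d}$ shows that
\[
z_{c'}\cQ^{p,d}\subset\nabla_{c'}\cQ^{p-1,d-2}+\cQ^{p-1,d-1},\qquad z_az_b\cQ^{p,d}\subset\cR\cQ^{p-2,d-4}+\cQ^{p-1,d-2}.
\]
In the same way, the first summand of $\cP^6$ is contained in $\nabla_{c'}(z_az_b\cQ^{5,7})$ plus the next two summands. It follows that
\[
\cP^6\subset\cR\cQ^{3,4}+\cR\nabla_{c'}\cQ^{3,3}+\nabla_{c'}\cQ^{4,5}+\cQ^{4,6}.
\]
Applying $\nabla_{c'}$ to a kernel amounts to composing on the right with $-\dv$. Lemma \ref{ext} therefore gives an operator
\[
L''\in\cR(\cO^1+\cO^1\dv)+\cO^2+\cO^2\dv+\Diff^2\ell,
\]
of scaling order $\leq2$, which has the same kernel as $L'$ off the diagonal.

So $L'-L''$ is a differential operator, of order at most $2$. Like $L$ and the operators $\Op(aE)$, it maps each fixed tensor supported in $\{|t|<2\delta\}$ to a tame one. Applying it to cut-off polynomials, we see that its coefficients are tame. Together with Lemma \ref{bounded} (2), this proves \eqref{str1}.

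We have $\BB_\eta(\varphi\eta)=0$ and $\JJ(\varphi g)=3\cR P\varphi$. So by \eqref{limit}, the operator $\varphi\mapsto L(\varphi g)-3b\cR P\varphi$ has scaling order $\leq2$. The same argument, using Proposition \ref{kernel} (2), gives \eqref{str2}.
\end{proof}

\subsection{Construction of a right inverse}
\begin{proposition}\label{inverse}
Assume that $b\neq0$ and let $\tilde L\in L+\Diff^1$. There is a linear map $f\mapsto(v,\xi)$ on $\cF$ such that
\[
\tilde Lv+K\xi=f,\qquad\|v\|_{H^k}+\|\xi\|_{H^k}\leq C_k\sum_{j\leq k}\langle u\rangle_j\|f\|_{H^{k+1-j}} .
\]
\end{proposition}
\begin{proof}
Formulas \eqref{str1} and \eqref{str2} also hold for $\tilde L$. Let $N_k(f)=[f]_{0,k}+[\dv f]_{0,k}$. For $w$ depending linearly on $f$, we write $w\in S^l$ if $[w]_{l,k}\leq C_k\tau^{-1}N_k(f)$.

\emph{Step 1: spin $2$.} For $X=(P-\zeta)^{-1}$ we have
\[
\dv X=X\dv+X(P\dv-\dv P)X,
\]
and $P\dv-\dv P\in\Diff^1$ by the Ricci identity. By \eqref{energy}, $X$ therefore gains one derivative and a factor $\tau^{-1}$ on the pair formed by a tensor and its divergence. By \eqref{stieltjes} so does $(P\ell)^{-1}$. Set
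\[
w=P^{-2}f,\qquad v_1=\nu^{-1}(P\ell)^{-1}P^{-1}f,
\]
so that $\nu\ell v_1=w$. Then
\[
w,\ v_1,\ \dv w,\ \dv v_1\in S^2,\qquad Pw,\ Pv_1,\ \dv Pw\in S^1 .
\]
It follows that $\cR^*w,\cR^*v_1\in S^1$. Commuting $P$ with $\dv$ twice, we also get $P\dv\dv w\in S^0$. Now
\[
\BB w=f+\cR(\dv\dv w-\tfrac13\cR^*w)+2\nabla^s\dv Pw-gP\dv\dv w .
\]
By \eqref{str1} we obtain $\tilde Lv_1-f-\cR\phi\in S^0$ for some $\phi\in S^1$.

\emph{Step 2: spin $0$.} Since $\ell\in\cO^1$, the operator $\ell P^{-1}$ is $O(\tau^{-1})$ for the norm $[\cdot]_{1,k}$. As $b\neq0$, we can solve $(3b+\nu'\ell P^{-1})\psi=-\phi$ by a Neumann series, with $\psi\in S^1$. Let $\varphi=P^{-1}\psi\in S^2$. By \eqref{str2} we have $\tilde L(\varphi g)+\cR\phi\in S^0$. So $v=v_1+\varphi g$ belongs to $S^2$, and $\tilde Lv-f\in S^0$.

\emph{Step 3: the divergence.} Let $\xi=(\dv K)^{-1}\dv f\in S^1$ and $\mathsf Ef=\tilde Lv+K\xi-f$. Then $\mathsf Ef\in S^0$. Moreover $\dv\mathsf Ef=\dv\tilde Lv\in S^0$, because $\dv\tilde L\in\Diff^2$ by \eqref{bianchi}. Thus $N_k(\mathsf Ef)\leq C_k\tau^{-1}N_k(f)$.

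The operator $\mathsf E$ does not depend on $\tau$. Choosing $\tau$ large for each $k$, we see that the Neumann series for $(1+\mathsf E)^{-1}$ converges in $\cF$, with norm at most $2$ for $N_k$. It remains to apply the construction to $(1+\mathsf E)^{-1}f$ and to take real parts.
\end{proof}

\begin{lemma}\label{dual}
Assume that $b\neq0$ and $u=0$, and let $L^t$ be the transpose of $L$. If $0<s\leq\delta$ and $f\in C_0^\infty(\{t<s\})$, there are $v,\xi$, smooth on $\{t\geq0\}$ and vanishing for $t\geq s$, such that
\[
L^tv+K\xi=f\ \hbox{ on }\{t\geq0\},\qquad\|v\|_{L^2}+\|\xi\|_{L^2}\leq C\|f\|_{H^1},
\]
with $C$ independent of $s$.
\end{lemma}
\begin{proof}
We check that $L^t$ has, for the reversed time orientation, all the properties of $L$ used in the last two propositions.

By the proof of Proposition \ref{structure}, $L$ is built from differential operators and operators $\Op(aE)$. Since $x\mapsto y(x,z)$ is a diffeomorphism, $L^t$ preserves smoothness. The expression $\Pi$ is symmetric under the exchange of $x$ and $y$, and by the Dirac equation the trace at either point produces the factor $m$. So Proposition \ref{kernel} holds for $L^t$. The expansion \eqref{limit} can be transposed. Finally, by covariance, $L$ maps the Lie derivative of $g$ along a vector field to that of $\cE$. Transposing gives $\dv L^t\in\Diff^1$.

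So Proposition \ref{inverse} applies to $L^t$. All operators in its proof are now advanced, so they preserve vanishing for $t\geq s$.
\end{proof}

\section{Maximal developments}\label{s6}
In this section we assume that $b\neq0$. A function is called \emph{flat} if it vanishes to infinite order on $\Sigma$.

\subsection{Local uniqueness}
\begin{proposition}\label{unique}
The metrics of two developments of a Cauchy datum coincide near $\Sigma$ in Gaussian coordinates.
\end{proposition}
\begin{proof}
By Lemma \ref{jets}, $g_1-g_2$ is flat. We work near a point of $\Sigma$, taken as the origin, where $g_1=\eta$. By time reversal it suffices to consider $t\geq0$.

Let $\psi$ be the local wave map from $g_2$ to $g_1$ with the Cauchy data of the identity. It differs from the identity by a flat map. Set $u=\psi_*g_2-g_1$ for $t\geq0$ and $u=0$ for $t\leq0$. Then $u$ is smooth, and the wave map equation gives
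\begin{equation}\label{gauge}
|K^tu|=|2\dv u-d\tr u|\leq C|u|\,|\nabla u| .
\end{equation}

Following Holmgren, we use $\tilde t=t+|\rx|^2$ as time coordinate, and realize the germ of the first solution as a model $(g_0,\Lambda_0^\pm)$. For small $s>0$, the support of $u$ in $\{\tilde t<s\}$ lies in the small lens $\{t\geq0,\ \tilde t<s\}$. Let $u_s$ be a Seeley extension of $u|_{\{\tilde t<s\}}$, supported in $\{0\leq\tilde t<2\delta\}$. Then $\cE(u_s)=\cE(0)$ on $\{\tilde t<s\}$. Indeed both sides vanish in the lens, and the other points have no part of the lens in their past.

Let $|\cdot|_k$ be the norm of $H^k(\{\tilde t<s\})$. By \eqref{quad} and \eqref{gauge}, there is an integer $d$ such that
\[
|Lu_s|_0+|K^tu|_0\leq C|u|_d^2 .
\]
With the notation of Lemma \ref{dual} we have $\langle u,f\rangle=\langle Lu_s,v\rangle+\langle K^tu,\xi\rangle$. By interpolation it follows that
\[
|u|_{-1}\leq C|u|_d^2\leq C'|u|_{-1}\,|u|_{2d+1}.
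\]
The constants do not depend on $s$, because the sets $\{\tilde t<s\}$ are translates of each other. Since $|u|_{2d+1}\to0$ as $s\to0$, we have $u=0$ near the origin. Thus $\psi$ is an isometry there for $t\geq0$. It fixes $\Sigma$, so it is the identity in Gaussian coordinates.
\end{proof}

\subsection{Local existence}
\begin{proposition}\label{exist}
Every Cauchy datum has a development.
\end{proposition}
\begin{proof}
Let $(g,\omega)$ be as in Definition \ref{defdata}. We realize its germ at a point of $\Sigma$, taken as the origin, as a model. Then $\cE(0)$ is flat near the origin. Let $\chi,\chi_1$ be cutoffs with small supports, equal to $1$ near $0$, and let
\[
f_s=1_{\{t\geq0\}}\,\chi(t/s)\chi_1(\rx)\,\cE(0).
\]
Then $f_s\to0$ in $\cF$ as $s\to0$. For $(u,\xi)\in\cF$ set
\[
\Phi(u,\xi)=\cE(u)-\cE(0)+K\xi+f_s\in\cF,
\]
where $K$ refers to $g_0+u$, and $u$ is extended to $t>\delta$ by a fixed Seeley operator.

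The derivative of $\Phi$ is $\tilde L\oplus K$ with $\tilde L\in L+\Diff^1$, if we include $\xi$ in the definition of $\langle u\rangle_k$. We apply Proposition \ref{nm} with $|\cdot|_k=\|\cdot\|_{H^{kd}}$ and $d$ large. Its hypotheses hold uniformly in $s$, by the tameness of $\cE(u)$, \eqref{quad}, Proposition \ref{inverse} and interpolation. So for $s$ small, $\Phi$ has a zero $(u,\xi)$.

Near the origin and for $t\geq0$, we then have $\cE(u)+K\xi=0$. Taking the divergence gives $(P-{\rm Ric})\xi=0$. By finite speed of propagation, $\xi=0$ and $\cE(u)=0$ for $t\geq0$ near the origin. Since $u$ vanishes for $t\leq0$, the Cauchy covariance on $\Sigma$ is unchanged. We argue in the same way for $t\leq0$. By Lemma \ref{jets}, we obtain a development of the restriction of the datum to a neighborhood of the given point.

We write these local developments in Gaussian coordinates. By Proposition \ref{unique}, their germs agree at every point of $\Sigma$ where two of them are defined. By paracompactness they come from a single metric on a neighborhood of $\Sigma$, which we shrink so that $\Sigma$ is a Cauchy surface. By Lemma \ref{jets} the covariance $c$ is Hadamard for this metric, and $\cE=0$ near $\Sigma$.
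\end{proof}

\subsection{The main theorem}
Embeddings of developments are understood to be isometric, to preserve the time orientation and to be the identity on the Cauchy surface. They then preserve the state. The restriction of a datum to an open set $U\subset\Sigma$ has the covariance $1_Uc\,1_U$.

\begin{theorem}\label{main}
Assume that $b\neq0$, and let $(h^{(0)},\dots,h^{(3)},c)$ be a Cauchy datum on $\Sigma$.
\begin{enumerate}
\item There is a development into which every development embeds. This \emph{maximal development} is unique up to isometry.
\item Let $U\subset\Sigma$ be open and connected. The domain of dependence of $U$ in any development embeds into the maximal development of the restriction of the datum to $U$.
\item If $m\neq0$, the maximal development is determined by $(h^{(0)},c)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use the gluing argument of Choquet-Bruhat and Geroch \cite{CG}, in the form given by Sbierski \cite{Sb}. It is an argument of Lorentzian geometry, in which the field equations enter only through the following four properties.
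\begin{enumerate}
\item[(a)] Every datum has a development.
\item[(b)] Two developments of a datum are isometric near the Cauchy surface.
\item[(c)] A spacetime with Cauchy surface $\Sigma$ which is a union of developments is a development.
\item[(d)] Let $V\subset M_1$ be a development contained in the development $M_1$, and let $\psi$ embed $V$ into the development $M_2$. Let $S\subset\overline V$ be a small spacelike hypersurface, near which $\psi$ extends smoothly to $\overline V$. Then $M_1$ and $M_2$ induce the same datum on $S\simeq\psi(S)$.
\end{enumerate}
Properties (a) and (b) are Propositions \ref{exist} and \ref{unique}. For (c), the state with Cauchy covariance $c$ restricts to the given state on each piece. It is Hadamard by propagation, and the condition $\cE=0$ is local in the pair $(g,\omega)$.

In (d), the derivatives of the two metrics agree on $S$ by continuity. Let us push $S$ towards $\Sigma$ along a timelike vector field, obtaining spacelike hypersurfaces $S_s\subset V$, $s>0$. The two covariances $\Lambda^+$ agree on $S_s\times S_s$. As spacelike hypersurfaces are non-characteristic, these restrictions are continuous in $s$. So the Cauchy covariances on $S$ agree. This proves (1).

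The domain of dependence of $U$ is a development of the restricted datum, so (2) follows from (1). Statement (3) follows from Lemma \ref{jets}.
\end{proof}

\section{Cauchy data and the exceptional case}\label{s7}
\subsection{Existence of Cauchy data}
Components below refer to the frame $(\p_t,e_1,e_2,e_3)$.

\begin{theorem}\label{data}
Let $m\neq0$, let $\Sigma$ be compact, and let $g=-dt^2+h_t$ be any metric near $\{0\}\times\Sigma$. Assume that for some Hadamard state $\omega$, the tensor $\cE=\cE(g,\omega)$ satisfies
\begin{equation}\label{dec}
\cE_{00}>\Big(\sum_j\cE_{0j}^2\Big)^{1/2}\quad\hbox{on }\Sigma .
\end{equation}
Then there is a Hadamard state $\omega'$ such that $\cE(g,\omega')$ is flat. If $b\neq0$, equation \eqref{sce} therefore has a solution with the same Taylor series as $g$ on $\Sigma$.
\end{theorem}

If $\Ein$ satisfies the strict energy inequality \eqref{dec}, then so does $\cE$ for $\kappa_1$ large, that is for a small Newton constant. For an arbitrary $g$, \eqref{dec} holds if $-\kappa_0$ is large.

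\begin{proof}
Let $p$ be the projection of \cite{GS}, and let $\cX$ be the Fr\'echet space of selfadjoint operators with smooth kernel on $\Sigma$. The Hadamard covariances are the operators $p+W$ with $W$ in the convex set
\[
\cC=\{W\in\cX:0\leq p+W\leq1\}.
\]
Let $T[W]$ be the contribution of $W$ to \eqref{defT}, and let $\cJ W$ be its Taylor series at $t=0$. The map $\cJ$ is linear and continuous from $\cX$ to the Fr\'echet space $\cY$ of Taylor series of conserved symmetric tensors. We must show that $\cJ W+y\in\cJ\cC$ whenever $W\in\cC$ and $y\in\cY$ satisfies \eqref{dec}. These $y$ form an open set. A convex set with non-empty interior has the same interior as its closure. So it suffices to show that $\cJ\cC$ has an interior point, and that $\cJ W+y\in\overline{\cJ\cC}$.

\emph{Step 1: $\cJ$ is onto.} Let $T^\circ$ be the trace-free spatial part of $T$. By conservation, $\cY$ is freely parametrized by the values at $t=0$ of
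\[
\cJ_0=\tr_gT,\quad\cJ_1=(\p_t\tr_gT,\,T^\circ,\,T_{0a}),\quad\cJ_n=(\p_t^n\tr_gT,\,\p_t^{n-1}T^\circ),\ n\geq2 .
\]
Each component of $\cJ_nW$ is the restriction to the diagonal of a differential operator of order $n$ applied to the kernel of $W$. If $W$ has the symbol $w$, its term of highest degree in $k$ is $(2\pi)^{-3}\int\tr(qw)\,dk$, where $q$ is a Hermitian matrix polynomial of degree $n$. By \eqref{defT}, the polynomials of $\tr_gT$, $T_{ij}$, $T_{00}$, $T_{0j}$ are
\[
m\Gamma_0,\qquad-\Gamma_{(i}k_{j)},\qquad-\Gamma(k),\qquad-k_j ,
\]
and a time derivative replaces $q$ by $\i[q,\Gamma(k)]$.

Call a matrix \emph{off-diagonal} if it anticommutes with $\Gamma(k)$. The polynomials of the $T_{0a}$ are linearly independent and have no off-diagonal part. The off-diagonal parts of the other polynomials of $\cJ_n$ are linearly independent, for three reasons. The map $q\mapsto\i[q,\Gamma(k)]$ is injective on off-diagonal matrices. Only the trace component anticommutes with $\gamma_5$. For a trace-free symmetric $s\neq0$, $\Gamma(sk)$ does not commute identically with $\Gamma(k)$.

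Hence $\cJ_nW$ can be prescribed by a kernel vanishing to order $n$ on the diagonal. By Borel's lemma, $\cJ$ is onto.

\emph{Step 2: $\cJ\cC$ has an interior point.} For $A\in\cX$ with $0\leq A\leq\frac12$, let
\[
\hat A=(1-p)A(1-p)-pAp,\qquad A^\sharp=(1-p)A(1-p)+pAp .
\]
Then $A^\sharp\leq p+\hat A\leq1-A^\sharp$ and $A\leq2A^\sharp$. Thus $\hat A+W\in\cC$ if $\pm2W\leq A$.

We claim that $\cJ\hat A$ stays bounded in $\cY$ when $A\in\cX$ stays bounded in $\Psi^{-5}_{1,0}(\Sigma)$. Write $H(t)=\epsilon(t)(2p(t)-1)+R_0(t)$, where $\epsilon(t)$ has the scalar principal symbol $|k|$ and $R_0(t)$ has order $0$. The evolved operator $\hat A(t)$ commutes with $p(t)$, so
\[
\p_t\hat A=\i[\epsilon,\hat A](2p-1)+\i[R_0,\hat A].
\]
By induction each $\p_t^n\hat A(0)$ is bounded in $\Psi^{-5}_{1,0}$. The claim follows, since symbols of order $-4$ are integrable.

Let $\Delta\geq0$ be the connection Laplacian and $\Pi_j=1_{[4^j,4^{j+1}[}(1+\Delta)$. Fix $0\leq\chi\in C_0^\infty(]0,\infty[)$ equal to $1$ on $[1,4]$. Consider the operators
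\[
F=\sum_ja_j2^{-5j}\chi(4^{-j}(1+\Delta)),\qquad0\leq a_j\leq1,\quad a_j=O(2^{-nj})\hbox{ for all }n .
\]
They lie in $\cX$ and form a bounded set in $\Psi^{-5}_{1,0}$. So all the $\cJ\hat F$ lie in one compact set $\cB_0\subset\cY$.

Let $\cB_1\subset\cY$ be compact. By Step 1 and the open mapping theorem, $\cB_1-\cB_0=\cJ\cB$ for a compact set $\cB\subset\cX$. The numbers $b_j=2\sup_{W\in\cB}\sum_l\|\Pi_jW\Pi_l\|$ are $O(2^{-nj})$ for all $n$, and $\pm2W\leq\sum b_j\Pi_j$ for $W\in\cB$. Choose $a_j=\min(1,2^{5j}b_j)$ and set $A_0=\frac14e^{-\Delta}$. Then $\pm2W\leq F+CA_0$ on $\cB$ for some $C$.

Given $y\in\cB_1$, take $W\in\cB$ with $\cJ W=y-\cJ\hat F$. For small $s>0$, independently of $y$, we have $\hat A_0+s\hat F+sW\in\cC$, and its image is $\cJ\hat A_0+sy$. So $\cJ\cC-\cJ\hat A_0$ absorbs every compact set. Since $\cY$ is metrizable, it is a neighborhood of $0$.

\emph{Step 3: $\cJ W+y\in\overline{\cJ\cC}$.} If $c$ is a Hadamard covariance, $\|B\|\leq1$ and $B-1$ is smoothing, then $BcB^*$ is again a Hadamard covariance. Let ${\rm op}_s$ be a selfadjoint semiclassical quantization with parameter $s\to0$, applied to symbols compactly supported in $k\neq0$. We use two kinds of moves.

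First let $B=1+\i X-X^2$, where $X=s^{3+n}{\rm op}_s(\varrho)$. Then $BcB^*-c$ has the leading symbol $s^{3+n}w$, where $w=\i[\varrho,\pi]$ is an arbitrary Hermitian off-diagonal symbol. As $s\to0$, the change of $\cJ_l$ tends to $0$ in $C^\infty(\Sigma)$ for $l<n$, and that of $\cJ_n$ tends to $(2\pi)^{-3}\int\tr(qw)\,dk$. By Step 1 this limit can be prescribed for all components other than $T_{0a}$. If $n\geq1$, the change of $T_{0a}$ tends to $0$.

The last statement also holds for $n=0$, if we take $w$ proportional to $\Gamma_0$ and $\varrho$ anticommuting with $\gamma_5$. The change of $T_{0a}$ has an expansion in powers of $s$ in $C^\infty(\Sigma)$, so it suffices to test it with a vector field $\xi$. By \eqref{defT},
\[
\int_\Sigma\xi^aT_{0a}[W]=\Tr(A_\xi W),\qquad A_\xi=-\tfrac12(\xi^0H+H\xi^0)+A_\xi',
\]
where $A_\xi'$ is of first order, has a scalar principal symbol and commutes with $\gamma_5$. Since $[c,H]=\i\p_tc$, the operator $[c,A_\xi]$ has order $0$ and its principal symbol commutes with $\gamma_5$. Hence $\Tr(A_\xi[X,c])=\Tr(X[c,A_\xi])\to0$. The terms of higher degree in $X$ are $O(s^2)$.

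Next let $B=1-s^4{\rm op}_s(\varrho)^2$, with $\varrho$ real and scalar. The change of $\cJ_0$ tends to $0$, and that of $(T_{00},T_{0j})$ tends to $4(2\pi)^{-3}\int\varrho^2(|k|,k_j)\,dk$. This equals $(y_{00},y_{0j})$ for a suitable symbol $\varrho=a(\rx)\chi(|k|)e^{\xi(\rx)\cdot k/|k|}$, because $y$ satisfies \eqref{dec}.

We apply the first move with $n=0$, then the second move, then the first move with $n=1,2,\dots,n_0$. This approximates the components $\cJ_0,\dots,\cJ_{n_0}$ of $\cJ W+y$ as well as we wish.
\end{proof}

\subsection{Failure of uniqueness for $b=0$}
Let $S=\frac12({\rm Ric}-\frac16Rg)$ be the Schouten tensor. For a symmetric tensor $X$, viewed as an endomorphism, let
\[
N_1(X)=(\tr X)g-X,\qquad N_2(X)=\tfrac12\big((\tr X)^2-\tr X^2\big)g-(\tr X)X+X^2 .
\]
We recall a classical formula, see \cite{BC} and \cite[Sect.~6.3]{BD}. For $m=0$, the conformal vacuum of a conformally flat spacetime satisfies
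\[
T=-\kappa_*N_2(S)+{\rm const}\cdot B^{(2)},\qquad\kappa_*=\frac{11}{720\pi^2}.
\]

\begin{theorem}\label{counter}
Let $m=b=0$, $\kappa_1>0$ and $\kappa_0=3\kappa_1^2/\kappa_*$. There is a Cauchy datum on $\mathbb S^3$ with two developments which are not isometric on any neighborhood of the Cauchy surface.
\end{theorem}
\begin{proof}
Set $s=\kappa_1/\kappa_*$. We have $\Ein=-2N_1(S)$ and $N_2(S-sg)=N_2(S)-2sN_1(S)+3s^2g$. On a conformally flat spacetime $B^{(1)}=0$, and $b=0$ means that $B^{(2)}$ drops out of $\cE$. So in the conformal vacuum
\[
\cE=\kappa_*N_2(S-sg),
\]
which vanishes if $S-sg$ has rank at most one.

Let $h$ be the round metric of curvature $2s$ on $\mathbb S^3$ and let $Y\neq0$ be a spherical harmonic of degree one. For a small function $f$ vanishing for $t\leq0$, consider the metrics of Stephani type \cite{St}
\[
g_f=-(1+f(t)Y)^2dt^2+h .
\]
The slices are totally geodesic and the Hessian of $Y$ is pure trace. So the curvature tensor is invariant under spatial rotations at each point. It follows that $g_f$ is conformally flat and that $S-sg_f$ is a multiple of $dt^2$.

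The developing map into the Einstein cylinder $-dt^2+h$ is the identity for $t\leq0$, and it is a conformal embedding for small $|t|$. Pulling back the conformal vacuum, we obtain a Hadamard state which solves \eqref{sce} together with $g_f$. The Cauchy datum at $t=0$ does not depend on $f$. The scalar curvature of $g_f$ is $12s+12sfY/(1+fY)$. It is constant if $f=0$. It is not constant on any neighborhood of $\{t=0\}$ if $f>0$ for $t>0$.
\end{proof}

\appendix
\section{}
We recall the version of the Nash--Moser theorem due to Saint Raymond \cite{SR}, with its proof. Let $|\cdot|_k$ be the norm of $H^{kd}$ on $\cF$. There are operators $S_\theta$, $\theta\geq1$, on $\cF$ such that
\[
|S_\theta v|_k\leq C\theta^{k-l}|v|_l,\qquad|v-S_\theta v|_l\leq C\theta^{l-k}|v|_k\qquad\hbox{for }l\leq k .
\]
To construct them, one extends $v$ to $t>\delta$ and convolves with a dilate of a Schwartz function supported in $\{t\geq0\}$, with integral $1$ and vanishing higher moments.

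\begin{proposition}\label{nm}
Let $\Phi:\{u\in\cF:|u|_3<\varepsilon_0\}\to\cF$ be twice continuously differentiable along segments. Assume that $\Phi'(u)$ is linear, that it has a right inverse $\Psi(u)$, and that for $k\geq1$
\[
\begin{array}{c}
|\Phi(u)|_k\leq C_k(1+|u|_{k+1}),\qquad|\Psi(u)f|_k\leq C_k(|f|_{k+1}+|u|_{k+1}|f|_2),\\[1mm]
|\Phi'(u)v|_2\leq C|v|_3,\qquad|\Phi''(u)(v,v)|_2\leq C|v|_3^2 .
\end{array}
\]
If $|\Phi(0)|_2$ is small enough, in terms of $\varepsilon_0$ and of these constants, then $\Phi$ has a zero.
\end{proposition}
\begin{proof}
Let $\theta_0\geq2$, $\theta_{n+1}=\theta_n^{5/4}$, $u_0=0$, and
\[
v_n=-\Psi(u_n)\Phi(u_n),\qquad u_{n+1}=u_n+S_{\theta_n}v_n .
\]
Suppose that $|u_j|_3<\varepsilon_0$ and $|\Phi(u_j)|_2\leq\theta_j^{-4}$ for $j\leq n$. Then $|v_j|_1\leq C\theta_j^{-4}$ and $|v_j|_k\leq C_k(1+|u_j|_{k+2})$. Hence
\[
1+|u_{j+1}|_{k+2}\leq C_k\theta_j^2(1+|u_j|_{k+2}).
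\]
Since $9+2<\frac54\cdot9$, this gives $|v_j|_k\leq C_k\theta_j^9$ for all $k$, with constants independent of $n$ and $\theta_0$. By interpolation, $|v_j|_k\leq C_k\theta_j^{-3}$ for all $k$.

For $\theta_0$ large it follows that $|u_{n+1}|_3<\varepsilon_0$, and by Taylor's formula that
\[
|\Phi(u_{n+1})|_2\leq C|v_n-S_{\theta_n}v_n|_3+C|v_n|_3^2\leq C\theta_n^{-6}\leq\theta_{n+1}^{-4}.
\]
So the induction runs if $|\Phi(0)|_2\leq\theta_0^{-4}$, and $u_n$ converges in $\cF$ to a zero of $\Phi$.
\end{proof}

\begin{thebibliography}{GMMPS}
\bibitem[BGM]{BGM} C.~B\"ar, P.~Gauduchon, A.~Moroianu, Generalized cylinders in semi-Riemannian and spin geometry, Math. Z. 249 (2005).
\bibitem[BD]{BD} N.~Birrell, P.~Davies, \emph{Quantum Fields in Curved Space}, Cambridge University Press, 1982.
\bibitem[BC]{BC} L.~Brown, J.~Cassidy, Stress tensors and their trace anomalies in conformally flat space-time, Phys. Rev. D 16 (1977).
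\bibitem[CG]{CG} Y.~Choquet-Bruhat, R.~Geroch, Global aspects of the Cauchy problem in general relativity, Comm. Math. Phys. 14 (1969).
\bibitem[DW]{DW} N.~V.~Dang, M.~Wrochna, Complex powers of the wave operator and the spectral action on Lorentzian scattering spaces, J. Eur. Math. Soc. 27 (2025).
\bibitem[DHP]{DHP} C.~Dappiaggi, T.-P.~Hack, N.~Pinamonti, The extended algebra of observables for Dirac fields and the trace anomaly of their stress-energy tensor, Rev. Math. Phys. 21 (2009).
\bibitem[GMMPS]{GMMPS} S.~Galanda, P.~Meda, S.~Murro, N.~Pinamonti, G.~Schmid, The semiclassical Einstein--Klein--Gordon system: asymptotic analysis of Minkowski spacetime, arXiv:2604.01047.
\bibitem[GS]{GS} C.~G\'erard, T.~Stoskopf, Hadamard states for quantized Dirac fields on Lorentzian manifolds of bounded geometry, Rev. Math. Phys. 34 (2022).
\bibitem[GoS]{GoS} H.~Gottschalk, D.~Siemssen, The cosmological semiclassical Einstein equation as an infinite-dimensional dynamical system, arXiv:1809.03812.
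\bibitem[HW]{HW} S.~Hollands, R.~Wald, Existence of local covariant time ordered products of quantum fields in curved spacetime, Comm. Math. Phys. 231 (2002).
\bibitem[H]{H} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem[Ho]{Ho} G.~Horowitz, Semiclassical relativity: the weak-field limit, Phys. Rev. D 21 (1980).
\bibitem[J]{J} B.~Ju\'arez-Aubry, Semiclassical gravity in static spacetimes as a constrained initial value problem, arXiv:2011.05947.
\bibitem[JKMS]{JKMS} B.~Ju\'arez-Aubry, B.~Kay, T.~Miramontes, D.~Sudarsky, On the initial value problem for semiclassical gravity without and with quantum state collapses, arXiv:2205.11671.
\bibitem[JM]{JM} B.~Ju\'arez-Aubry, S.~Modak, Semiclassical gravity with a conformally covariant field in globally hyperbolic spacetimes, arXiv:2110.01719.
\bibitem[K]{K} W.~Kami\'nski, Elementary proof of symmetry of the off-diagonal Seeley--DeWitt (and related Hadamard) coefficients, arXiv:1904.03708.
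\bibitem[MP]{MP} P.~Meda, N.~Pinamonti, Linear stability of semiclassical theories of gravity, arXiv:2201.10288.
\bibitem[MPS]{MPS} P.~Meda, N.~Pinamonti, D.~Siemssen, Existence and uniqueness of solutions of the semiclassical Einstein equation in cosmological models, Ann. Henri Poincar\'e 22 (2021).
\bibitem[MR]{MR} R.~Melrose, N.~Ritter, Interaction of nonlinear progressing waves for semilinear wave equations, Ann. of Math. 121 (1985).
\bibitem[Mo]{Mo} V.~Moretti, Proof of the symmetry of the off-diagonal Hadamard/Seeley--deWitt's coefficients in $C^\infty$ Lorentzian manifolds by a local Wick rotation, Comm. Math. Phys. 212 (2000).
\bibitem[N]{N} D.~Noakes, The initial value formulation of higher derivative gravity, J. Math. Phys. 24 (1983).
\bibitem[P]{P} N.~Pinamonti, On the initial conditions and solutions of the semiclassical Einstein equations in a cosmological scenario, Comm. Math. Phys. 305 (2011).
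\bibitem[PS]{PS} N.~Pinamonti, D.~Siemssen, Global existence of solutions of the semiclassical Einstein equation for cosmological spacetimes, Comm. Math. Phys. 334 (2015).
\bibitem[SV]{SV} H.~Sahlmann, R.~Verch, Microlocal spectrum condition and Hadamard form for vector-valued quantum fields in curved spacetime, Rev. Math. Phys. 13 (2001).
\bibitem[SR]{SR} X.~Saint Raymond, A simple Nash--Moser implicit function theorem, Enseign. Math. 35 (1989).
\bibitem[Sa]{Sa} K.~Sanders, Static symmetric solutions of the semi-classical Einstein--Klein--Gordon system, Ann. Henri Poincar\'e 23 (2022).
\bibitem[Sb]{Sb} J.~Sbierski, On the existence of a maximal Cauchy development for the Einstein equations: a dezornification, Ann. Henri Poincar\'e 17 (2016).
\bibitem[St]{St} H.~Stephani, \"Uber L\"osungen der Einsteinschen Feldgleichungen, die sich in einen f\"unfdimensionalen flachen Raum einbetten lassen, Comm. Math. Phys. 4 (1967).
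\bibitem[W]{W} R.~Wald, The back reaction effect in particle creation in curved spacetime, Comm. Math. Phys. 54 (1977).
\bibitem[Z]{Z} J.~Zahn, The renormalized locally covariant Dirac field, Rev. Math. Phys. 26 (2014).
\end{thebibliography}
\end{document}
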